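\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\jp}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Blow-up for the hard sphere Boltzmann equation]
{Finite time blow-up for the hard sphere Boltzmann equation outside an arbitrarily small reflecting obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the three dimensional Boltzmann equation for elastic hard spheres, with specular reflection, can blow up in finite time. For every nonzero, nonnegative, continuous and compactly supported initial datum, however small and smooth, there is an obstacle of arbitrarily small diameter, located away from the support of the datum, outside which the unique bounded solution has finite lifespan. On the torus, blow-up occurs for data $\rho_0(x)\mu(v)$ of fixed amplitude and arbitrarily small relative entropy. The obstacle is a union of polyhedra with at most one accumulation point. The proof uses mirrors to make a part of the gas follow a reduced equation, for which the conservation of momentum in collisions yields a Riccati inequality.
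\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Boltzmann equation
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0,x,v)=F_0(x,v),
\end{equation}
for a density $F(t,x,v)\ge0$ of particles with velocity $v\in\R^3$ and position $x\in\Omega=X\setminus\cK$. Here $X$ is $\R^3$ or $\T^3$, and $\cK$ is a compact obstacle. The particles are hard spheres:
\[
Q(f,h)=Q^+(f,h)-\nu_f\,h,\qquad
Q^+(f,h)=\frac1{4\pi}\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v_*')h(v')\,d\sigma dv_*,
\]
where
\[
\nu_f(v)=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,\qquad
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
On $\partial\Omega$, with unit normal $n$, we impose specular reflection:
\begin{equation}\label{BC}
F(t,x,v)=F(t,x,v-2(v\cdot n)n).
\end{equation}
The obstacle is at rest and supplies neither mass nor energy to the gas.

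\subsection{Basic properties and mild solutions}\mbox{}

\noindent$\bullet$ {\bf Obstacles.} A \emph{polyhedron} is a finite, possibly empty, union of compact convex polytopes with nonempty interior. An \emph{obstacle} is either a polyhedron or a set $\{x_*\}\cup\bigcup_{j\ge1}P_j$, where the $P_j$ are disjoint polyhedra which avoid $x_*$, shrink to $x_*$, and have finite total surface area.

\noindent$\bullet$ {\bf Billiard flow.} Free flight and specular reflection define a flow $\Phi_t$ on $\Omega\times\R^3$, which preserves $|v|$ and the Lebesgue measure, see \cite[Chapter 6]{CFS}. Parametrizing trajectories by their reflections gives, for $\Gamma\subset\partial\Omega$ and $\psi\ge0$,
\begin{equation}\label{flux}
\int_{\Omega\times\R^3}\#\{\text{reflections on $\Gamma$ during }[0,T]\}\,\psi(|v|)\,dxdv
\le T\operatorname{area}(\Gamma)\int_{\R^3}|v|\psi(|v|)\,dv .
\end{equation}
Thus almost every trajectory has finitely many reflections in finite time, and misses the edges and $x_*$. So $\Phi_t$ is defined almost everywhere for all $t$.

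\noindent$\bullet$ {\bf Mild solutions.} Let $\jp v=(1+|v|^2)^{1/2}$ and $\|F\|_k=\|\jp v^kF\|_{L^\infty}$, the supremum being taken over all variables that are not fixed. A \emph{solution on $[0,T]$} is a function $F\ge0$ with $\|F\|_{16}<\infty$ such that, for almost every $z=(x,v)$ and all $t\le T$,
\[
F(t,\Phi_tz)=F_0(z)+\int_0^tQ(F,F)(\tau,\Phi_\tau z)\,d\tau .
\]
By Lemma \ref{local} below, every $F_0\ge0$ with $\|F_0\|_{16}<\infty$ has a unique solution on a maximal interval $[0,T_*)$, and $T_*$ is bounded below independently of the obstacle. We call $T_*$ the \emph{lifespan}.

\subsection{Brief review of previous results}
Renormalized solutions exist globally for large data, by DiPerna and Lions \cite{DL}, see \cite{H} for boundaries. The preprint \cite{OA} claims that they are not unique for some rough data. Whether a bounded solution of the hard sphere equation can become unbounded in finite time is a basic question of the theory.

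The known results for hard spheres go in the direction of regularity. Illner and Shinbrot \cite{IS} proved global existence for small localized data in $\R^3$. Near a Maxwellian, specular reflection in convex domains was treated by Guo \cite{G} and by Kim and Lee \cite{KL}. Data of large amplitude and small entropy were introduced by Duan, Huang, Wang and Yang \cite{DHWY}, see also \cite{DW}. Cao \cite{C}, whose paper is our starting point, extended that theory on $\T^3$ to polynomial weights for all cutoff potentials $|v-v_*|^\gamma$, $-3<\gamma\le1$, building on \cite{GMM}. Zhu \cite{Z} recently removed all smallness for hard spheres when the data depend on one space variable. For a large data criterion in three dimensions see \cite{HJKLP}.

Blow-up is known when the loss term is deleted \cite{ACI}. It has also been obtained for very hard potentials, which grow faster than the hard sphere kernel, for the Landau equation in \cite{BCGJVY} and for the cutoff Boltzmann equation in \cite{JSWZZ}. Obstructions to producing singularities from the known Euler implosions for physical kernels are given in \cite{GHS}. To our knowledge, no blow-up from bounded, rapidly decaying data has been published for three dimensional elastic hard spheres, in any domain.

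\subsection{Main results and notations}
We write $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, $\|f\|_{L^1_2}=\|\jp v^2f\|_{L^1}$, $f_*=f(v_*)$ and $a_+=\max\{a,0\}$. For $v=(v_1,v_2,v_3)$ we put
\[
\hat v=v/|v|,\qquad \tilde v=(v_1,-|v_2|,-|v_3|).
\]

\begin{thm}\label{T1}
Let $X=\R^3$ and $0\le F_0\in C_c(\R^3\times\R^3)$, $F_0\not\equiv0$. For every $\delta_0>0$ there is an obstacle $\cK$ with the following properties.
\begin{itemize}
\item The diameter and the surface area of $\cK$ are less than $\delta_0$, the set $\Omega=\R^3\setminus\cK$ is connected, and $F_0(x,\cdot)=0$ for $x$ near $\cK$.
\item The solution of \eqref{BE}--\eqref{BC} in $\Omega$ has a finite lifespan $T_*$, and
\begin{equation}\label{blow}
\limsup_{t\uparrow T_*}\|F(t)\|_5=\infty,\qquad
\int_0^{T_*}\Big\|\int_{\R^3}\jp vF(t,\cdot,v)\,dv\Big\|_{L^\infty(\Omega)}dt=\infty .
\end{equation}
\end{itemize}
\end{thm}

Blow-up also occurs in finite volume and arbitrarily close to equilibrium in entropy.

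\begin{thm}\label{T2}
Let $X=\T^3$. There is an absolute constant $A>1$ with the following property. For every ball $B\subset\T^3$ there are an obstacle $\cK\subset B$ with connected complement and a function $\rho_0$, smooth except possibly at one point, with
\[
1\le\rho_0\le A,\qquad \rho_0=1\quad\text{outside }B,
\]
such that the solution with datum $F_0=\rho_0(x)\mu(v)$ has lifespan $T_*\le1$ and satisfies \eqref{blow}.
\end{thm}

We add some comments.

\noindent$\bullet$ Theorem \ref{T1} applies to arbitrarily small $C_c^\infty$ data. Without the obstacle, their solutions are global by \cite{IS}.

\noindent$\bullet$ By \eqref{blow}, the local mass or energy becomes unbounded. The breakdown is therefore more than a loss of decay in $v$.

\noindent$\bullet$ The data $\rho_0(x)\mu(v)$ are the model example of large amplitude data in \cite{DHWY,C}. In Theorem \ref{T2} their amplitude is fixed, while the relative entropy and the weighted $L^1_xL^\infty_v$ norms of $F_0-\mu$ are $O(|B|)$. So the global existence theorems of those papers have no version which is uniform in the domain.

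\subsection{Strategies and ideas of the proof}
Consider a short, very thin tube parallel to $e_1$. Suppose that the particles entering from the left have an isotropic profile $g(|v|)$, and that nothing enters from the right. Inside the tube $F\approx f:=g(|v|)1_{v_1>0}$. Collisions conserve momentum and send some particles backward, so the forward particles gain momentum:
\[
\int Q(f,f)(v_1)_+\,dv=\int Q^+(f,f)(-v_1)_+\,dv\ \ge\ c\Big(\int_0^\infty g(s)s^3\,ds\Big)^2 .
\]
Hence the quantity $m=\int_0^\infty F(s\omega)s^3ds$ increases along the tube, on average over the outgoing directions $\omega$.

At the exit we place a small mirror which sends a narrow pencil of direction $\omega$ into a funnel. Reflections preserve the value of $F$, and the funnel spreads the pencil over a half sphere of directions. It thus feeds a second, much thinner tube with a new isotropic profile. Almost all the gas is discarded at each step, but this does not matter for a pointwise bound. For a long chain of tubes, $g$ follows the reduced equation \eqref{red}, and $m$ satisfies
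\[
m'\ge c_0m^2-2\Lambda(t)m+S(t).
\]
The coefficients come from the surrounding gas, which enters the tubes through their exits. It first provides a seed $S>0$. Later it disperses, so that $\Lambda$ decays and $m$ blows up.

We never need upper bounds for the true solution in this device. We assume $\|F\|_{16}\le N$, use this to justify the reduced equation, and reach a contradiction. This gives one polyhedron for each $N$. Infinitely many of them are then combined by means of an $L^1$ stability estimate whose constant depends on only one of the two solutions.

The idea of engineering a blow-up as a machine is due to Tao \cite{T}, who modified the nonlinearity of the Navier--Stokes equation. Singular boundary points were used for fluid blow-up by Elgindi and Jeong \cite{EJ}. The funnel is the light cone condenser of optics \cite{W}, and the design of billiards with prescribed scattering is developed in \cite{P}.

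\subsection{Remark on the obstacle}
The obstacle depends on the datum, and we claim no regularity of $\partial\Omega$ at $x_*$. Our theorems do not decide whether blow-up occurs without boundary or in smooth domains. For finite polyhedra, Theorem \ref{amp} gives blow-up or arbitrarily large growth within a fixed time. Consequently, a proof of global regularity for hard spheres must use some property of the transport beyond those shared by all billiard flows.

\subsection{Organization of the paper}
Section \ref{s2} contains estimates for $Q$ and facts on billiards. Local existence and stability are treated in Section \ref{s3}, and the reduced equation in Section \ref{s4}. In Section \ref{s5} we realize the reduced equation by a polyhedron. The two theorems are proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

We use Carleman's representation \cite{Ca}
\begin{equation}\label{carl}
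Q^+(f,h)(v)=Q^+(h,f)(v)=\frac1\pi\int_{\R^3}\frac{f(u)}{|u-v|}\Big(\int_{\Pi_{v,u}}h\Big)du,
\end{equation}
where $\Pi_{v,u}$ is the plane through $v$ orthogonal to $u-v$. Estimates of the next kind go back to Carleman, see also \cite{GMM,C,Z}.

\begin{lem}\label{gain}
For $f\ge0$ and $k\ge12$ we have
\begin{align}
\jp v^kQ^+(f,f)&\le\|f\|_k\big(\tfrac12\nu_f+C_k\|f\|_5\big),\label{g1}\\
\jp v^{12}|Q^+(f,h)|&\le\|h\|_{12}\big(\tfrac14\nu_f+C\|f\|_{14}\big),\label{g2}\\
|Q^+(f,h)|&\le C\|f\|_5\|h\|_{L^1}^{2/3}\|h\|_{L^\infty}^{1/3}.\label{g3}
\end{align}
\end{lem}

\begin{proof}
Fix $v$ and a small $\eta=\eta(k)$. Write $f=f_<+f_>$, where $f_<(u)=f(u)1_{\jp u\le\eta\jp v}$. If $\jp u\le\eta\jp v$, then $|u-v|\ge(1-2\eta)\jp v$. The distance $D$ from $0$ to $\Pi_{v,u}$ is at least $|v|-2|u|$, so also $\jp D\ge(1-2\eta)\jp v$. The integral of $\jp\cdot^{-k}$ over $\Pi_{v,u}$ equals $\frac{2\pi}{k-2}\jp D^{2-k}$. Hence
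\[
Q^+(f_<,\jp\cdot^{-k})(v)\le\frac{2}{k-2}(1-2\eta)^{-k}\jp v^{-k}\nu_f(v)\le\frac14\jp v^{-k}\nu_f(v).
\]
For $j>3$ we also have
\[
\int\frac{f_>(u)}{|u-v|}\,du+\sup_u\int_{\Pi_{v,u}}f_>\le C_{j,\eta}\|f\|_j\jp v^{2-j}.
\]
Now \eqref{g1} follows from $Q^+(f,f)\le2Q^+(f_<,f)+Q^+(f_>,f_>)$, with $j=5$ and $j=k$. Similarly \eqref{g2} follows with $j=14$. For \eqref{g3}, put $f$ in the plane integral and use $\int|h(u)||u-v|^{-1}du\le C\|h\|_{L^1}^{2/3}\|h\|_{L^\infty}^{1/3}$.
\end{proof}

Applying \eqref{g1} to $\jp\cdot^{-16}$ gives
\begin{equation}\label{g4}
\|Q^+(f,h)\|_{15}+\|\nu_fh\|_{15}\le C\|f\|_{16}\|h\|_{16}.
\end{equation}
By \eqref{g3} and translation invariance, $Q^+(f,f)(v)$ and $\nu_f(v)$ are jointly continuous in $v$ and in $f\in L^1$ on each set $\{f\ge0,\ \|f\|_{16}\le N\}$.

\begin{cor}\label{diff}
Let $f,\bar f\ge0$ with $\|f\|_{16},\|\bar f\|_{16}\le N$, and put $w=f-\bar f$, $\nu=\frac12(\nu_f+\nu_{\bar f})$. Suppose that $\jp v^{12}|w|\le e$ outside a set $E$ with $\int_E\jp v^{-16}dv\le\epsilon\le1$. Then
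\[
\jp v^{12}|Q(f,f)-Q(\bar f,\bar f)+\nu w|\le(\tfrac12\nu+C_N)e+C_N\epsilon^{1/8}.
\]
\end{cor}

\begin{proof}
The expression to be estimated is $Q^+(f+\bar f,w)-\frac12(f+\bar f)\nu_w$. For $w1_{E^c}$ we use \eqref{g2}. For $w1_E$, the gain term is at most $C_N\min\{\epsilon^{2/3},\jp v^{-15}\}$ by \eqref{g3} and \eqref{g4}. The other term is at most $C_N\epsilon^{1/2}\jp v^{-15}$ by the Cauchy--Schwarz inequality.
\end{proof}

The term $\frac12\nu e$ will be absorbed along trajectories as follows.

\begin{lem}\label{ode}
Let $w,\zeta$ be absolutely continuous on $[0,t]$ with $\zeta(0)=0$, let $\nu,\varsigma\ge0$ be integrable, and let $e\ge0$ be nondecreasing. If $|w'+\nu w-\zeta'|\le(\frac12\nu+C)e+\varsigma$, then
\[
|w(t)|\le|w(0)|+\tfrac12e(t)+\int_0^t(Ce+\varsigma)\,d\tau+2\sup|\zeta| .
\]
\end{lem}

\begin{proof}
Use Duhamel's formula, integrate the term with $\zeta'$ by parts, and note that $\int_0^t\nu(\tau)\exp(-\int_\tau^t\nu)\,d\tau\le1$.
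\end{proof}

The first assertion of the next lemma is classical, compare \cite{S}. Vertices are counted as points of edges.

\begin{lem}\label{bill}
Let $\cK$ be a polyhedron and $L>0$. A trajectory of length at most $L$ which avoids the edges has at most $C_L$ reflections. Moreover:
\begin{enumerate}
\item For every $x\in\Omega$, the trajectory from $x$ in almost every direction never meets an edge and never returns to $x$.
\item Let $p\in\Omega$, let $\delta$ be small and $|x-p|\ge\sqrt\delta$. The directions in which the trajectory from $x$ meets $\bar B(p,3\delta)$ within length $L$ have measure at most $C_L\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Near a point $o\in\partial\Omega$, the domain is a polyhedral cone with vertex $o$. In this cone, reflections preserve $|x-o|$, $(x-o)\cdot v$ and $|(x-o)\times v|$. So the radial projection of a trajectory to the unit sphere about $o$ has length at most $\pi$, as for a straight line. By compactness, every sufficiently short arc of the projection meets only faces through one common edge. In a dihedral wedge the number of reflections is bounded, by unfolding. This bounds the number of reflections near $o$, and the compactness of $\partial\Omega$ gives the first assertion.

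Hence at most $C_L$ sequences of faces can be met from a given point. On the torus we count in the periodic lift. For each sequence the trajectory unfolds to a straight segment. The exceptional directions in (1) then lie on countably many great circles, and those in (2) lie in at most $C_L$ caps of radius $C\sqrt\delta$.
\end{proof}

\section{Local existence and stability}\label{s3}

\begin{lem}[Local existence]\label{local}
Let $\cK$ be an obstacle, $k\ge16$, $F_0\ge0$ and $\|F_0\|_k<\infty$. There is a unique maximal solution, its lifespan satisfies $T_*\ge c/\|F_0\|_{16}$, and
\begin{equation}\label{tame}
\|F(t)\|_k\le2\|F_0\|_k\exp\Big(C_k\int_0^t\|F(\tau)\|_5\,d\tau\Big).
\end{equation}
If $T_*<\infty$, then \eqref{blow} holds.
\end{lem}

\begin{proof}
Starting from $F^0=0$, solve along trajectories
\[
\tfrac d{dt}F^{n+1}+\nu_{F^n}F^{n+1}=Q^+(F^n,F^n),\qquad F^{n+1}(0)=F_0 .
\]
The iterates are nonnegative. By \eqref{g1}, the bound $\|F^n\|_k\le M:=4\|F_0\|_k$ is preserved on $[0,c_k/M]$. The differences $w^n=F^n-F^{n-1}$ satisfy
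\[
\tfrac d{dt}w^{n+1}+\tfrac12(\nu_{F^n}+\nu_{F^{n-1}})w^{n+1}=Q^+(F^n+F^{n-1},w^n)-\tfrac12(F^{n+1}+F^n)\nu_{w^n}.
\]
By \eqref{g2} and Lemma \ref{ode}, $\|w^{n+1}\|_{12}\le(\frac12+CMt)\|w^n\|_{12}$ on $[0,t]$. So the iterates converge to a solution on a time interval of length $c_k/M$. Uniqueness follows from Corollary \ref{diff} with $E=\emptyset$, Lemma \ref{ode} and Gr\"onwall's lemma.

Let $M_k(t)=\sup_{\tau\le t}\|F(\tau)\|_k$. By \eqref{g1},
\[
M_k(t)\le\|F_0\|_k+\tfrac12M_k(t)+C_k\int_0^t\|F(\tau)\|_5M_k(\tau)\,d\tau .
\]
This gives \eqref{tame}, shows that the lifespan does not depend on $k$, and proves the first part of \eqref{blow}. For the second part we quote \cite[Lemma 4.1]{Z}: for $k>6$ there are $\eta\in(0,1)$ and $C_k$ such that
\[
\jp v^kQ^+(f,f)\le\|f\|_k\Big((1-\eta)\nu_f+C_k\int_{\jp u\ge\eta\jp v}|u_1-v_1|f(u)\,du\Big),\qquad f\ge0 .
\]
The last integral is at most $(1+\eta^{-1})\int\jp uf\,du$, so the same argument applies. The quoted lemma is used nowhere else.
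\end{proof}

Let $\cK$ be a polyhedron. We call $(t,x,v)\in[0,T]\times\Omega\times\R^3$ \emph{regular} if its backward trajectory meets no edge during $[0,t]$. Regular points form a relatively open set. By Lemma \ref{bill}, for \emph{every} $(t,x)$ almost every $v$ gives a regular point.

\begin{lem}\label{cont}
Let $\cK$ be a polyhedron. Let $F_0$ be continuous on $X\times\R^3$, and radial in $v$ for $x$ near $\cK$. Then a solution on $[0,T]$ has a representative which is continuous on the regular set. In particular $(t,x)\mapsto F(t,x,\cdot)\in L^1_2$ is continuous on $[0,T]\times\Omega$.
\end{lem}

\begin{proof}
Define the iterates of Lemma \ref{local} at all regular points by Duhamel's formula. Suppose that each $F^n(t)$ is continuous at its regular points. Then $x\mapsto F^n(t,x,\cdot)\in L^1$ is continuous by dominated convergence, so $\nu_{F^n}$ and $Q^+(F^n,F^n)$ are continuous in $(x,v)$. A regular trajectory depends continuously on its endpoint, except for its velocity at the finitely many reflection times. Since $F_0$ is radial near $\cK$, the function $F_0\circ\Phi_{-t}$ is continuous on the regular set. By dominated convergence so is $F^{n+1}$.

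The iterates converge uniformly. When the iteration is restarted at a time $t_1$, we keep Duhamel's formula from time $0$ and put $F^n=F$ on $[0,t_1]$. Finitely many steps cover $[0,T]$.
\end{proof}

\begin{lem}\label{cons}
Suppose that $X=\T^3$, or that $F_0$ has compact support. Then $\int_{\Omega\times\R^3}F\jp v^2$ is conserved. If $\Omega=\R^3$, then $\int F$ and $\int F|x-tv|^2$ are conserved too.
\end{lem}

\begin{proof}
The weights are constant along trajectories and are collision invariants. So it suffices to prove rapid decay in $x$ when $X=\R^3$. Let $F_0=0$ for $|x|\ge R$, fix $V\ge1$, and put
\[
e(t)=\operatorname{ess\,sup}\{\|F(\tau,x)\|_{12}:\tau\le t,\ |x|\ge R+V\tau\}.
\]
Backward trajectories with $|v|\le V$ remain in this region. For $|v|>V$, \eqref{tame} gives $\jp v^{12}F\le C_kV^{12-k}$ for every $k$. Corollary \ref{diff} with $\bar f=0$ and Lemma \ref{ode} give $e(t)\le C_kV^{12-k}+\frac12e(t)+C\int_0^te$. Hence $e(T)\le C_kV^{12-k}$, as required.
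\end{proof}

In the next lemma it is essential that the constant does not depend on the size of $F$. Weak--strong estimates of this type originate in \cite{L}. The use of the positive part together with the conservation of energy is adapted from the homogeneous theory, see \cite{LM}.

\begin{lem}[Stability]\label{stab}
Let $\Omega_0$ be the complement of a polyhedron, let $\cK'\subset\Omega_0$ be an obstacle, and let $\Omega=\Omega_0\setminus\cK'$. Let $\bar F$ and $F$ be solutions on $[0,T]$ in $\Omega_0$ and $\Omega$, both as in Lemma \ref{cons}, and extend $F$ by zero. Then
\[
\sup_{t\le T}\int_{\Omega_0}\|F-\bar F\|_{L^1_2}\,dx\le C\Big(\int_\Omega\|F_0-\bar F_0\|_{L^1_2}\,dx+\operatorname{area}(\partial\cK')+|\cK'|\Big),
\]
where $C$ depends only on $T$ and $\|\bar F\|_{16}$.
\end{lem}

\begin{proof}
Let $\Delta$ be the quantity in parentheses, $\phi=\jp v^2$, $\psi=\phi1_{\bar F>F}$ and $a=\bar F\bar F_*-FF_*$. Since $0\le\psi(v')+\psi(v_*')\le\phi+\phi_*$, the weak form of $Q$ gives
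\[
\int\big(Q(\bar F,\bar F)-Q(F,F)\big)\psi\,dv\le\iint|v-v_*|\,\phi\,(a_+-a1_{\bar F>F})\,dvdv_* .
\]
If $\bar F>F$ at $v$, the last bracket is $(-a)_+\le\bar F(F_*-\bar F_*)_+$. Otherwise it is $a_+\le\bar F(\bar F_*-F_*)_+$. So the right side is at most $C\|\bar F\|_{16}\|F-\bar F\|_{L^1_2}$.

Along almost every trajectory of $\Omega$, the function $(\bar F-F)_+$ is absolutely continuous, except for jumps of size at most $\|\bar F\|_{16}\jp v^{-16}$ at the reflections on $\cK'$. By \eqref{flux}, $U(t)=\int_{\Omega\times\R^3}(\bar F-F)_+\phi$ therefore satisfies
\[
U(t)\le C\Delta+C\int_0^t\int_\Omega\|F-\bar F\|_{L^1_2}\,dxd\tau .
\]
Finally $|F-\bar F|=2(\bar F-F)_++F-\bar F$. By Lemma \ref{cons} this gives $\int_{\Omega_0}\|F-\bar F\|_{L^1_2}dx\le2U+C\Delta$. Gr\"onwall's lemma concludes the proof.
\end{proof}

\section{Blow-up for the reduced equation}\label{s4}

Let $0\le G\in C([0,T];L^1_2(\R^3))$ be even in $v_2$ and in $v_3$, with $\|G\|_{16}<\infty$. For an unknown $g(t,s)\ge0$, $s\ge0$, we put
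\[
f^\pm(t,v)=g(t,|v|)1_{\pm v_1>0}+G(t,v)1_{\pm v_1<0}.
\]
The reduced equation is
\begin{equation}\label{red}
\partial_tg(t,s)=\frac1{2\pi}\sum_\pm\int_{\mathbb S^2}(\pm\omega_1)_+\,Q(f^\pm,f^\pm)(t,s\omega)\,d\omega,\qquad g(0)=g_0,
\end{equation}
where $g_0\ge0$ is continuous and $\|g_0\|_{16}<\infty$. The weights in \eqref{red} have total mass one, and $f^\pm(t,s\omega)=g(t,s)$ on their support. So we may average \eqref{g1} and \eqref{g2} in $\omega$ and repeat the iteration of Lemma \ref{local}, with $M=4(\|g_0\|_{16}+\|G\|_{16})$. This gives a continuous solution $g\ge0$, which can be continued within $[0,T]$ as long as $\|g(t)\|_{16}$ stays bounded.

We associate with $G$ the continuous functions
\[
\Lambda(t)=\int|v|G\,dv,\qquad
S(t)=\frac1{16\pi}\iint_{v_1v_{*1}>0}\big(|v-v_*|-|v_1+v_{*1}|\big)_+^2\,GG_*\,dvdv_* .
\]

\begin{lem}\label{ricc}
There is an absolute constant $c_0>0$ such that $m(t)=\int_0^\infty g(t,s)s^3ds$ satisfies
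\[
m'\ge c_0m^2-2\Lambda m+S .
\]
\end{lem}

\begin{proof}
By \eqref{red} and $\int Q(f,f)v_1\,dv=0$,
\[
m'=\frac1{2\pi}\sum_\pm\int Q(f^\pm,f^\pm)(\pm v_1)_+\,dv=\frac1{4\pi}\sum_\pm\int Q(f^\pm,f^\pm)|v_1|\,dv .
\]
We have $|v_1'|+|v'_{*1}|=\max\{|v_1+v_{*1}|,|v-v_*||\sigma_1|\}$, and $|\sigma_1|$ is uniformly distributed on $[0,1]$. Hence
\begin{multline}\label{id}
\int Q(f,f)|v_1|\,dv=\frac14\iint\big(|v-v_*|-|v_1+v_{*1}|\big)_+^2ff_*\,dvdv_*\\
-\iint_{v_1v_{*1}<0}|v-v_*|\min\{|v_1|,|v_{*1}|\}ff_*\,dvdv_* .
\end{multline}
The kernel of the second integral is at most $2|v||v_*|$. For $f=f^\pm$ one of the two factors there is $g$ and the other is $G$. Since $\int_{\pm v_1>0}|v|g\,dv=2\pi m$, these integrals add up to at most $8\pi m\Lambda$.

In the first integral, the pairs with two factors $G$ contribute $S$ to $m'$. Among the pairs with two factors $g$, we keep those with $|\hat v_1|,|\hat v_{*1}|<\frac14$ and $\hat v\cdot\hat v_*<0$. For them
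\[
|v-v_*|-|v_1+v_{*1}|\ge\Big(\frac1{\sqrt2}-\frac14\Big)(|v|+|v_*|)\ge\frac9{10}\sqrt{|v||v_*|}.
\]
The restrictions involve only the directions and define a set of positive measure. So these pairs contribute at least $c_0m^2$.
\end{proof}

Fix $T$ and $g_0$. We say that $G$ is \emph{explosive} if the solution of
\begin{equation}\label{y}
y'=c_0y^2-2\Lambda y+S,\qquad y(0)=\int_0^\infty g_0(s)s^3\,ds,
\end{equation}
blows up at a time strictly less than $T$.

\begin{cor}\label{expl}
Let $G$ be explosive. Then $\|g(t)\|_{16}$ is unbounded on the interval of existence of $g$. Moreover there is $\theta>0$ such that every $G'$ of the above class with $\int_0^T\|G'-G\|_{L^1_2}dt<\theta$ is explosive.
\end{cor}

\begin{proof}
The first claim follows from $m\ge y$. For the second, write $y=y_1/y_2$, where $y_1'=-2\Lambda y_1+Sy_2$, $y_2'=-c_0y_1$ and $y_2(0)=1$. Blow-up means that $y_2$ has a zero in $(0,T)$. The zero is simple, so it persists under perturbations of $(\Lambda,S)$ which are small in $L^1(0,T)$. Now $\Lambda[G']$ is close to $\Lambda[G]$ and $S[\min\{G,G'\}]$ is close to $S[G]$ in $L^1(0,T)$. Replacing $S[\min\{G,G'\}]$ by the larger function $S[G']$ can only increase $y$.
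\end{proof}

\section{Realization of the reduced equation by a polyhedron}\label{s5}

Let $\Omega_0$ be the complement of a polyhedron, and let $\bar F$ be a solution on $[0,T]$ in $\Omega_0$ as in Lemma \ref{cont}. We say that a point $p\in\Omega_0$ is \emph{explosive for $\bar F$} if the function
\[
G(t,v)=\bar F(t,p,\tilde v)
\]
is explosive. The aim of this section is the following result.

\begin{thm}\label{amp}
Let $p$ be explosive for $\bar F$ and let $N>0$. For every sufficiently small $\delta>0$ there is a polyhedron $P\subset B(p,2\delta)$, with $\operatorname{area}(\partial P)\le30\delta^2$ and with $B(p,2\delta)\setminus P$ connected, which has the following property. If $F$ is a solution on $[0,T]$ in $\Omega_0\setminus P$ with
\[
F_0=\bar F_0\quad\text{for }x\notin B(p,3\delta),\qquad F_0=g_0(|v|)\quad\text{for }x\in B(p,2\delta),
\]
then $\|F\|_{16}>N$.
\end{thm}

\subsection{Choice of the parameters}
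We take $p$ as the origin. By Corollary \ref{expl} there are $t_1\in(0,T)$ and $s_1>0$ such that $g$ exists on $[0,t_1]$ and
\begin{equation}\label{large}
\jp{s_1}^{16}g(t_1,s_1)>N+1 .
\end{equation}
From now on $C$ may depend on $N$, $T$, $\bar F$, $s_1$ and $g|_{[0,t_1]}$, but not on the parameters chosen below. Let $\epsilon>0$ be small and $V=1/\epsilon$, so that $1/V<s_1<V$.

The functions
\[
q^\pm(t,v)=Q^+(f^\pm,f^\pm)(t,v)-g(t,|v|)\nu_{f^\pm}(t,v)
\]
are continuous on $[0,t_1]\times\R^3$ and even in $v_2$ and $v_3$. They equal $Q(f^\pm,f^\pm)$ where $\pm v_1>0$. For $n\ge0$ let $e^n=(-1)^ne_1$, and let $f^n,q^n$ stand for $f^\pm,q^\pm$ with the sign $(-1)^n$.

We choose a sequence of unit vectors $\omega^n$, with an even period $n_0$, such that $\omega^n\cdot e^n$, $\omega^n_2$, $\omega^n_3$ are positive and
\begin{equation}\label{quad}
\Big|\sum_{n<n_0}\lambda_n\,q^n(t,s\omega^n)-\partial_tg(t,s)\Big|\le\epsilon\jp V^{-12}\quad(t\le t_1,\ s\le V),\qquad
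\lambda_n=\frac{|\omega_1^n|^{-1}}{\sum_{i<n_0}|\omega^i_1|^{-1}} .
\end{equation}
To do so, approximate the measure $\omega_1d\omega$ on the open positive octant by finitely many atoms, and repeat each atom a suitable number of times to approximate its weight. Use these vectors for even $n$, and their reflections in the plane $\omega_1=0$ for odd $n$. Then fix $0<\kappa\le\epsilon$ with $\omega^n\cdot e^n\ge2\kappa$ for all $n$.

By Lemma \ref{bill} there is a compact set $W\subset\{v_1v_2v_3\ne0\}$, invariant under sign changes of the coordinates, with $\int_{W^c}\jp v^{-16}dv\le\epsilon$, such that the backward trajectory of $(0,v)$ in $\Omega_0$ meets no edge and does not return to $0$ when $v\in W$.

Next we take $\delta$ sufficiently small, and then $\ell\ll\delta$ sufficiently small, each depending on all previous choices.

\subsection{Construction of the polyhedron}
The polyhedron $P$ consists of a corner, pipes and mirrors.

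\noindent$\bullet$ {\bf The corner} is $P_c=[-\delta,\delta]^3\setminus\{x_2>0,\ x_3>0\}$. Its role is to make the surrounding gas even in $v_2$ and $v_3$, so that reflections in a square tube do not change its distribution.

\noindent$\bullet$ {\bf The skeleton.} Let $d=\ell^3$, $n_*=\lceil VT/\ell\rceil+1$, $a_0=(0,\ell,\ell)$, and
\[
b_n=a_n+\ell e^n,\qquad c_n=b_n+d\omega^n,\qquad a_{n+1}=c_n+de^{n+1}.
\]
Since $n_*d\ll\ell$, the polygonal path $a_0b_0c_0a_1\dots b_{n_*}$ lies in $B(0,5\ell)\cap\{x_2,x_3\ge\ell\}$. The points $c_{n-1},a_n,b_n$ lie, in this order, on a line parallel to $e_1$. The coordinates $x_2,x_3$ of this line increase strictly with $n$. So the path is simple.

Project these lines to the $(x_2,x_3)$-plane, and add the reflections of the resulting points in the two axes. Call this finite set $Y$. Choose a compact set $W'\subset W$, invariant under sign changes, with $\int_{(W')^c}\jp v^{-16}dv\le2\epsilon$, such that $(v_2,v_3)$ is never parallel to a segment joining two distinct points of $Y$ when $v\in W'$.

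The $n$-th pipe will lie within distance $r$ of $[a_n,b_n]$, and the $n$-th mirror within distance $r$ of $c_n$. We fix $r\ll d$ so small that two conditions hold. First, disjoint parts of the skeleton have disjoint $2r$-neighborhoods. Second, no line in the plane with direction $(v_2,v_3)$, $v\in W'$, passes within distance $r$ of two distinct points of $Y$.

\noindent$\bullet$ {\bf The mirrors.} For $n<n_*$, the $n$-th mirror is a small cube with one face centered at $c_n$. The outer normal of that face is a positive multiple of $e^{n+1}-\omega^n$. So it reflects the direction $\omega^n$ into $e^{n+1}$.

\noindent$\bullet$ {\bf The pipes.} For $n\le n_*$, write $x=a_n+\xi e^n+x^\perp$ with $x^\perp\perp e_1$. Given $\beta=\beta_n>0$, put $\varrho(\xi)=\beta^3+\beta(-\xi)_+$. The $n$-th pipe is the solid
\[
\{-\beta\le\xi\le\ell,\quad\varrho(\xi)\le|x^\perp|_\infty\le2\varrho(\xi)\}.
\]
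It surrounds a \emph{funnel}, where $\xi<0$, followed by the \emph{tube} $\cT_n=\{0<\xi<\ell,\ |x^\perp|_\infty<\beta^3\}$. We call $\xi=0$ the entrance and $\xi=\ell$ the exit of the tube. Reflections in a tube only change the signs of $v_2$ and $v_3$.

\begin{lem}\label{optics}
The numbers $\beta_0,\beta_1,\dots$ can be chosen successively, as small as we like, so that the following holds. Almost every backward trajectory starting in $\cT_{n+1}$ with $\hat v\cdot e^{n+1}\ge\kappa$ leaves that tube through its entrance and, after a further length at most $3d$, enters $\cT_n$ through its exit with $|\hat v-\omega^n|\le\ell$.
\end{lem}

\begin{proof}
Suppose $\beta_n$ is fixed. Write $\beta=\beta_{n+1}$ and $e=e^{n+1}$, and let $u=-\hat v$ be the direction of the backward motion. The trajectory reaches the entrance with $-u\cdot e\ge\kappa$. The normals of the funnel which point into the gas have a positive component along $-e$. So each reflection increases $-u\cdot e$, and the trajectory reaches $\xi=-\beta$ within length $\beta/\kappa$.

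The walls of the funnel lie on a cone with vertex $o=a_{n+1}+\beta^2e$. Hence $|(x-o)\times u|$ is constant in the funnel. It is at most $2\beta^2$ at the entrance. At $\xi=-\beta$ we have $|x-o|\ge\beta$, and $x-o$ makes an angle $O(\beta)$ with $-e$. Therefore $|u+e|=O(\beta)$ there.

Thus, as $\beta\to0$, the state $(x,u)$ on leaving the funnel tends uniformly to $(a_{n+1},-e)$. The ray from this limiting state hits the center $c_n$ of the mirror transversally. It then crosses the center $b_n$ of the exit of $\cT_n$ with $u=-\omega^n$, after a total length $2d$. It keeps a positive distance from all other pieces of $P$. The lemma follows by continuity.
\end{proof}

We take the mirrors and the $\beta_n$ so small that $\operatorname{area}(\partial P)\le30\delta^2$. The pieces of $P$ are disjoint solid balls and solid tori, so $B(0,2\delta)\setminus P$ is connected.

\subsection{Comparison with the reduced equation}

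\begin{proof}[Proof of Theorem \ref{amp}]
Suppose that $\|F\|_{16}\le N$. All statements on trajectories are meant almost everywhere. This is legitimate since the flows preserve measure.

\smallskip
\emph{Step 1. The gas which has not met $P$.}
Let $\mathcal G$ be the set of $(t,x,v)$ with $|v|\ge\delta^{1/4}$ whose backward trajectory in $\Omega_0$ avoids $\bar B(0,3\delta)$ during $[0,t]$. Such a trajectory stays in $\mathcal G$, is also a trajectory of $\Omega_0\setminus P$, and starts where $F_0=\bar F_0$. Let $e_0(t)$ be the essential supremum of $\jp v^{12}|F-\bar F|$ over the points of $\mathcal G$ with time at most $t$.

If $|x|\ge\sqrt\delta$, the set $E=\{v:(t,x,v)\notin\mathcal G\}$ satisfies $\int_E\jp v^{-16}dv=o(1)$ as $\delta\to0$, uniformly in $(t,x)$. This follows from Lemma \ref{bill}(2) after discarding large speeds. At such positions we apply Corollary \ref{diff}.

In $B(0,\sqrt\delta)$ we only use \eqref{g4}. Fix a ball $B(0,\delta_1)\subset\Omega_0$. Each passage through $B(0,\sqrt\delta)$ has length at most $2\sqrt\delta$, and consecutive passages are separated by a length at least $\delta_1$. So the time spent there is at most $2\sqrt\delta\,(T/\delta_1+\delta^{-1/4})=o(1)$. Lemma \ref{ode} gives $e_0(t)\le\frac12e_0(t)+C\int_0^te_0+o(1)$. Hence, for small $\delta$,
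\begin{equation}\label{out}
\jp v^{12}|F-\bar F|\le\epsilon\quad\text{on }\mathcal G .
\end{equation}
The required smallness of $\delta$ does not depend on the shape of $P$.

\smallskip
\emph{Step 2. The gas which enters through the exits.}
Let $x\in\cT_n$ and $v\in W'$ with $v\cdot e^n<0$. Backward in time, the particle moves monotonically in the direction $e^n$ and leaves through the exit. So it meets neither the $n$-th pipe again nor the mirror at $c_{n-1}$. Unfolding its reflections on $P_c$, we see from the choice of $r$ that it meets no other pipe or mirror.

Since $\ell\ll\delta$ and $W$ avoids the coordinate planes, the particle is reflected by each of the two inner faces of $P_c$ toward which it moves. It therefore reaches the sphere $|x|=4\delta$ with velocity $\tilde v\in W$, within a time $C_W\delta$.

For small $\delta$ the rest of its backward trajectory avoids $\bar B(0,3\delta)$. Indeed, it first leaves $B(0,\delta_1)$ along a straight line. If returns occurred for a sequence $\delta\to0$, compactness would give a velocity in $W$ whose trajectory returns to $0$, which is excluded.

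We may thus use \eqref{out} on the sphere, \eqref{g4} on the short remaining piece of the trajectory, and the uniform continuity of $\bar F$ near $[0,T]\times\{0\}\times W$. For small $\delta$ this gives
\begin{equation}\label{back}
\jp v^{12}|F(t,x,v)-G(t,v)|\le3\epsilon\qquad(t\ge C_W\delta,\ x\in\cT_n,\ v\in W',\ v\cdot e^n<0).
\end{equation}

\smallskip
\emph{Step 3. The gas which follows the chain.}
For $x\in\cT_n$ put $L(x)=n\ell+(x-a_n)\cdot e^n$. Call $(t,x,v)$, with $t\le t_1$ and $x\in\cT_n$, \emph{good} if
\[
L(x)>Vt,\qquad1/V\le|v|\le V,\qquad\hat v\cdot e^n\ge\kappa .
\]
Let $e(t)$ be the essential supremum of $\jp v^{12}|F(\tau,x,v)-g(\tau,|v|)|$ over good points with $\tau\le t$.

Follow a good point backward, and let $s$ be its speed and $v(\tau)$ its velocity. By Lemma \ref{optics}, it passes through the preceding tubes in order. In each of these tubes $\cT_i$, its direction is within $\ell$ of $\omega^i$, up to the signs of the last two components. The coordinate $L$ changes at a rate at most $V$ in the tubes, and has the same value at the two ends of each transfer. So the trajectory never reaches the entrance of $\cT_0$, and all its points in the tubes are good. At time $0$ it lies in $B(0,2\delta)$, where $F_0=g_0(s)$. The total time it spends outside the tubes is at most $3dV(n_*+1)=O(\ell^2)$.

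Put $q(\tau)=q^i(\tau,v(\tau))$ while the particle is in $\cT_i$, and $q(\tau)=0$ otherwise. Define
\[
\zeta(\tau)=\jp s^{12}\int_0^\tau\big(q(\tau')-\partial_tg(\tau',s)\big)\,d\tau' .
\]
The crossing of a preceding tube $\cT_i$ takes the time $(1+O(\ell))\,\ell/(s|\omega^i_1|)$. So a block of $n_0$ tubes is crossed in a time $O(\ell)$, with a fraction $\lambda_i+O(\ell)$ of it spent in $\cT_i$. The tube of the starting point and the incomplete blocks also take a time $O(\ell)$. Here the implied constants depend on $V,\kappa,n_0$. By \eqref{quad} and uniform continuity, $\sup|\zeta|\le(T+1)\epsilon$ for small $\ell$.

Suppose that the particle is at $x\in\cT_i$ at a time $\tau\ge C_W\delta$. By the definition of $e$ and by \eqref{back},
\[
\jp u^{12}|F(\tau,x,u)-f^i(\tau,u)|\le e(\tau)+3\epsilon
\]
for all $u$ outside a set $E$ with $\int_E\jp u^{-16}du\le C\epsilon$. At the velocity $v(\tau)$ we have $f^i=g(\tau,s)$ and $Q(f^i,f^i)=q(\tau)$. So, by Corollary \ref{diff}, the function $w=\jp s^{12}(F-g)$ along the trajectory satisfies
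\[
|w'+\nu w-\zeta'|\le(\tfrac12\nu+C)(e+3\epsilon)+C\epsilon^{1/8}.
\]
The remaining times have total length at most $\epsilon$ for small $\delta$ and $\ell$. At those times we put $\nu=0$ and use $|w'-\zeta'|\le C$, which follows from \eqref{g4}. Lemma \ref{ode} yields
\[
e(t)\le\tfrac12e(t)+C\int_0^te\,d\tau+C\epsilon^{1/8},\qquad\text{hence}\qquad e(t_1)\le C\epsilon^{1/8}.
\]

All points of $\cT_{n_*}$ satisfy $L>VT$. By \eqref{large} and the continuity of $g$, we obtain $\jp v^{16}F\ge N+1-C\epsilon^{1/8}$ on a set of $(t,x,v)$ of positive measure. If $\epsilon$ was chosen small enough, this contradicts $\|F\|_{16}\le N$.
\end{proof}

\section{Finite time blow-up}\label{s6}

We first find an explosive point in the whole space.

\begin{lem}\label{start}
Let $F_0$ be as in Theorem \ref{T1}, and suppose that its solution $F$ in $\R^3$ is global. Then there are $T>0$ and a point $p$ outside the spatial support of $F_0$ which is explosive for $F$, with $g_0=0$.
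\end{lem}

\begin{proof}
By Lemma \ref{cont}, $F$ is continuous. The set $\{x+tv:F_0(x,v)>0,\ t>0\}$ contains an open cone $\mathcal C$. For $p\in\mathcal C$, Duhamel's formula gives $t_0>0$ such that $F(t_0,p,\cdot)$ is positive on some ball. Then $Q^+(F,F)(t_0,p,\cdot)$ is positive on the concentric open ball of $\sqrt2$ times the radius. By continuity and Duhamel's formula, so is $F(t_0,p,\cdot)$. Repeating this gives $F(t_0,p,\cdot)>0$ everywhere. Hence $S(t_0)>0$ for the function $G$ associated with $p$.

For $R\ge1$, Lemma \ref{cons} and $t|v|\le|x-tv|+|x|$ give
\[
\int_{|x|<2R}\int|v|F\,dvdx\le\frac{CR}{1+t}.
\]
For large $R$, the set $U=\mathcal C\cap\{R<|x|<2R\}$ has volume at least $cR^3$ and does not meet the spatial support of $F_0$. Let $I(t,p)=\int_0^t\Lambda\,d\tau$, where $\Lambda(\tau)\le4\int|v|F(\tau,p,v)dv$. By Fatou's lemma,
\[
\frac1{|U|}\int_U\liminf_{t\to\infty}\frac{I(t,p)}{\log t}\,dp\le\frac C{R^2}<\frac14 .
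\]
So there are $p\in U$ and $t_n\to\infty$ with $I(t_n,p)\le\frac14\log t_n$. Since $I$ is nondecreasing in $t$, it follows that $\int_0^\infty e^{-2I}dt=\infty$.

Suppose that the solution $y$ of \eqref{y} were global. It is nonnegative, and positive for $t\ge t_0$. Then $z=e^{2I}y$ satisfies $-(1/z)'\ge c_0e^{-2I}$ on $[t_0,\infty)$, which is impossible. We take $T$ larger than the blow-up time of $y$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
We begin with a solution $F^0$ in $\Omega_0=X$, a time $T$, a profile $g_0$, and a ball $B_1=B(p_1,R_1)$ whose center is explosive.

For Theorem \ref{T1}, let $F^0$ be the solution with datum $F_0$ in $\R^3$. If its lifespan is finite, we take $\cK=\emptyset$. Otherwise we take $g_0=0$, and $T$ and $p_1$ from Lemma \ref{start}. We choose $R_1<\delta_0/2$ so that $F_0$ vanishes for $x$ near $\bar B_1$.

For Theorem \ref{T2}, let $F^0=\mu$, $g_0=A\mu$, $T=1$ and $B_1\subset B$. Here $\Lambda\le2$. Choose $A>1$ so large that $c_0y(0)\ge8$. Then $y'\ge\frac12c_0y^2$, so $y$ blows up by time $\frac14$ and every point is explosive.

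\smallskip
\emph{The induction.} Suppose that we have the complement $\Omega_{j-1}$ of a polyhedron, a solution $F^{j-1}$ in it on $[0,T]$, and a ball $B_j=B(p_j,R_j)$ with $\bar B_j\subset\Omega_{j-1}$ whose center is explosive for $F^{j-1}$. Let $P_j$ be given by Theorem \ref{amp} with $p=p_j$, $N=j$ and a small $\delta=\delta_j$ such that $30\delta_j^2\le R_j/2$. Take $\chi_j\in C_c^\infty(B(p_j,3\delta_j))$ with $0\le\chi_j\le1$ and $\chi_j=1$ on $B(p_j,2\delta_j)$. Put
\[
\Omega_j=\Omega_{j-1}\setminus P_j,\qquad F^j_0=(1-\chi_j)F_0^{j-1}+\chi_j\,g_0(|v|).
\]
In Theorem \ref{T1} the datum is unchanged. In Theorem \ref{T2} it keeps the form $\rho_0\mu$ with $1\le\rho_0\le A$. In both cases Lemmas \ref{cont} and \ref{cons} apply. If the solution $F^j$ in $\Omega_j$ has lifespan at most $T$, the construction stops and the theorem is proved. Otherwise Theorem \ref{amp} gives
\[
\Theta_j:=\int_0^T\int_{\Omega_j\times\R^3}\big(F^j-j\jp v^{-16}\big)_+\,dxdvdt>0 .
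\]

We now specify $\delta_j$ so that a new explosive point exists. Let $\theta$ be given by Corollary \ref{expl} at $p_j$. By Lemma \ref{cont} there is a ball $B'\subset B_j$ centered at $p_j$ such that
\[
\int_0^T\|F^{j-1}(t,x)-F^{j-1}(t,p_j)\|_{L^1_2}\,dt<\frac\theta8\qquad(x\in B').
\]
The constant in Lemma \ref{stab} does not depend on $F^j$. We can therefore fix $\delta_j$ in advance so small that $|B(p_j,3\delta_j)|<\frac12|B'|$ and
\[
\int_0^T\int_{\Omega_j}\|F^j-F^{j-1}\|_{L^1_2}\,dxdt<\frac\theta{16}|B'| .
\]
Then some $p_{j+1}\in B'\setminus\bar B(p_j,3\delta_j)$ satisfies $\int_0^T\|F^j(t,p_{j+1})-F^{j-1}(t,p_j)\|_{L^1_2}dt<\theta/4$. The substitution $v\mapsto\tilde v$ increases the $L^1_2$ norm by a factor at most $4$. So $p_{j+1}$ is explosive for $F^j$.

Finally we choose $R_{j+1}\le R_j/2$ with $\bar B_{j+1}\subset B_j\setminus\bar B(p_j,3\delta_j)$. By Lemma \ref{stab}, we may take $R_{j+1}$ so small that the following holds. Remove from $\Omega_j$ any obstacle in $B_{j+1}$ of surface area at most $R_{j+1}$, and change $F_0^j$ only in $B_{j+1}$, by at most $g_0(|v|)$. Then every solution $F$ on $[0,T]$ of the resulting problem satisfies
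\begin{equation}\label{close}
\int_0^T\int_{\Omega_j\times\R^3}|F-F^j|\,dxdvdt<\Theta_j .
\end{equation}

\smallskip
\emph{The limit.} If the construction never stops, the nested balls $B_j$ shrink to a point $x_*$. Let
\[
\cK=\{x_*\}\cup\bigcup_{j\ge1}P_j,\qquad F_0=\lim_{j\to\infty}F^j_0 .
\]
The balls $\bar B(p_j,3\delta_j)$ are disjoint, and $\sum_{i\ge j}\operatorname{area}(\partial P_i)\le R_j$. So $\cK$ is an obstacle in $B_1$ with connected complement, and $F_0$ has the required form.

Suppose that the solution $F$ in $X\setminus\cK$ had lifespan greater than $T$. Choose $j$ larger than its norm $\|F\|_{16}$ on $[0,T]$. Then $(F^j-j\jp v^{-16})_+\le|F^j-F|$, which contradicts \eqref{close}. Hence $T_*\le T$, and \eqref{blow} follows from Lemma \ref{local}.
\end{proof}

\end{document}
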